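\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=28mm]{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newcommand{\tc}{\mathrm{TC}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title[Average distortion of transportation cost]{Transportation cost on doubling spaces has doubly logarithmic average distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a finite $\lambda$-doubling metric space of aspect ratio $\Delta$. We prove that the square root of the transportation cost metric on $M$ embeds into Hilbert space with quadratic average distortion $O(\sqrt{\log\lambda+\log\log\Delta})$, and that neither term can be improved. For the earth mover distance on the $n\times n$ grid, we obtain a near neighbor data structure with polynomial size, sublinear query time and approximation $O(\log\log n)$. Embeddings into $L_1$ cannot give a factor of smaller order than $\log n$.
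\end{abstract}

\maketitle

\noindent\textbf{AI usage statement.}
The results, proofs and text of this paper were produced by an AI model, with \cite{DKOS} as the starting point. They have not been checked by a human reader.

\section{Introduction}

The earth mover distance between probability measures on a finite metric space $M$ is the norm of their difference in the transportation cost space $\tc(M)$. The standard way to search a large collection of such measures, for instance images on the grid $[n]^2=\{1,\dots,n\}^2$, is to embed $\tc(M)$ into $L_1$. Charikar \cite{Cha} and Indyk and Thaper \cite{IT} did this for the grid with distortion $O(\log n)$. Naor and Schechtman \cite{NS} proved that the distortion must be unbounded, and Gartland and Ostrovskii \cite{GO} recently showed that $\log n$ is the correct order (see \cite{GORY} for higher dimensions). Thus this method cannot be improved.

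One would like to know whether the factor $\log n$ reflects a stronger obstruction, which would also defeat other methods. Bourgain \cite{Bou} found a cotype obstruction for Hamming cubes. On the other hand, Dilworth, Kutzarova, Ostrovskii and Speckhofer \cite{DKOS} proved that transportation cost spaces on diamond graphs have cotype~$2$, although their $L_1$-distortion is of the largest possible order. For near neighbor search, the relevant obstruction is the presence of expanders \cite{ANNRW1}, and finite cotype does not exclude them \cite{Univ}. The purpose of this paper is to show that, on grids, this obstruction is exponentially smaller than the $L_1$-distortion, and to turn this into an algorithm.

For a normed space $X$, let $\gamma(X)$ be the least constant $\gamma$ such that
\begin{equation}\label{eq:gap}
 (1-\lambda_2(A))\sum_{u,v}\pi_u\pi_v\|x_u-x_v\|
 \le \gamma\sum_{u,v}\pi_ua_{uv}\|x_u-x_v\|
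\end{equation}
for every finite stochastic matrix $A=(a_{uv})$, reversible with respect to a positive probability vector $\pi$, and all $x_v\in X$. Here $\lambda_2(A)$ is the second largest eigenvalue. By a duality going back to \cite{Rab,Naor14}, recalled in Section~\ref{sec:main}, this is equivalent to the following. For every finitely supported probability measure $\mu$ on $X$, there is a map $\phi$ from $X$ to a Hilbert space with
\begin{equation}\label{eq:embedding}
 |\phi(x)-\phi(y)|^2\le\|x-y\|\quad(x,y\in X),\qquad
 \iint|\phi(x)-\phi(y)|^2\,d\mu\,d\mu\ge\frac1\gamma\iint\|x-y\|\,d\mu\,d\mu.
\end{equation}
In other words, $\sqrt{\gamma(X)}$ is the quadratic average distortion of the metric $\|x-y\|^{1/2}$ in Hilbert space.

Since $\gamma(L_1)\le1$, the embeddings above give $\gamma(\tc([n]^2))=O(\log n)$. Naor's average John theorem \cite{Naor21}, which states that $\gamma(X)=O(\log\dim X)$, gives the same bound. To our knowledge, no better estimate was known, either for $\gamma$ or for the approximation achievable by near neighbor data structures of polynomial size. The sketches of \cite{ADIW} give approximation $O(1/\varepsilon)$, but they have size $n^{\varepsilon}$, and sketches of constant size and constant approximation do not exist \cite{AKR}. For sets of $s$ points in high dimension, the data-dependent hashing of Jayaram, Waingarten and Zhang \cite{JWZ} gives approximation $\widetilde O(\log s)$.
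\bigskip

A metric space is \emph{$\lambda$-doubling} if each ball can be covered by $\lambda$ balls of half the radius. Its \emph{aspect ratio} is its diameter divided by the least nonzero distance. The letters $C$ and $c$ denote positive absolute constants.

\begin{theorem}\label{thm:main}
If $M$ is a finite $\lambda$-doubling metric space of aspect ratio $\Delta$, then
\begin{equation*}
 \gamma(\tc(M))\le C\log\bigl(\lambda\log(4\Delta)\bigr).
\end{equation*}
If $M$ is a finite connected weighted graph with no $K_h$ minor and aspect ratio $\Delta$, then $\gamma(\tc(M))\le C_h\log\log(4\Delta)$, where $C_h$ depends only on $h$.
\end{theorem}

In particular, $\gamma(\tc([n]^d))\le C(d+\log\log n)$ for $n\ge3$, where the grid has the $\ell_1$ metric. Hence an expander of bounded degree that embeds into $\tc([n]^2)$ with distortion $D$ has at most $(\log n)^{O(D)}$ vertices. For the $n$th diamond graph we get $\gamma=O(\log n)$, while the $L_1$-distortion has order $n$.

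The next theorem is the algorithmic counterpart. Put $b=|M|\log(4\Delta)$. By an \emph{operation} we mean an elementary operation on real numbers, or the solution of a linear or convex quadratic program with $b^{O(1)}$ variables and constraints. Such programs are solvable in polynomial time \cite{KTK}; we do not track bit complexity.

\begin{theorem}\label{thm:ann}
Let $M$ be a finite $\lambda$-doubling space of aspect ratio $\Delta$, and let $0<\rho\le1$. Any $N$ points of $\tc(M)$ can be stored in a randomized data structure, consisting of $N^{1+\rho}b^{O(1)}$ numbers, with the following property. Given a query $q\in\tc(M)$ within distance $1$ of some stored point, it returns, with probability at least $3/4$, a stored point $p$ with
\begin{equation*}
 \|p-q\|\le C_\rho\log\bigl(\lambda\log(4\Delta)\bigr).
\end{equation*}
A query takes $C_\rho N^\rho(b\log(2N))^{O(1)}$ operations. The structure is built by solving polynomially many programs of polynomial size in $N$ and $b$. The constant $C_\rho$ depends only on $\rho$.
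\end{theorem}

The term $\log\lambda$ in Theorem~\ref{thm:main} is necessary, by a construction of Khot and Naor \cite{KN}. We show that the other term is necessary too.

\begin{theorem}\label{thm:lower}
There are finite $64$-doubling spaces $M$ of arbitrarily large aspect ratio $\Delta$ such that $\gamma(\tc(M))\ge c\log\log\Delta$.
\end{theorem}

These spaces are not grids, and we do not determine whether $\gamma(\tc([n]^2))$ is bounded.

We now fix the notation. All metric spaces have at least two points, and $B(a,r)$ is the closed ball. The space $\tc(M)$ consists of the real functions $x$ on $M$ with sum zero. By Kantorovich duality, its norm is
\begin{equation*}
 \|x\|=\max\{\langle x,f\rangle:\Lip(f)\le1\},\qquad \langle x,f\rangle=\sum_{a\in M}x(a)f(a).
\end{equation*}
We use a multiscale version of the sparse covers of Awerbuch and Peleg \cite{AP}. For $\beta,K\ge1$, a family $\cQ$ of nonempty subsets of $M$ is a \emph{$(\beta,K)$-cover} if
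\begin{enumerate}
\item every ball $B(a,r)$, $r\ge0$, is contained in some $Q\in\cQ$ with $\diam Q\le\beta r$;
\item every point belongs to at most $K$ members of $\cQ$.
\end{enumerate}
The members of $\cQ$ are called \emph{cells}. Theorem~\ref{thm:main} will be deduced from the following statement.

\begin{theorem}\label{thm:cover}
If a finite metric space $M$ has a $(\beta,K)$-cover, then
\begin{equation*}
 \gamma(\tc(M))\le32\beta\log(35\beta K).
\end{equation*}
\end{theorem}

\section{A truncation inequality}

The usual embedding into $L_1$ loses a constant at each scale, and so loses a factor comparable to $K$. In the inequality below, the sum over all scales occurs only in an error term. We will later make this term smaller than a negative power of $K$, at a cost of $\log K$. The first step of the proof is a form of Lipschitz truncation in the manner of Acerbi and Fusco \cite{AF}.

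Fix a $(\beta,K)$-cover $\cQ$ of $(M,d)$. For $Q\in\cQ$, define the seminorm
\begin{equation*}
 \|x\|_Q=\max\{\langle x,f\rangle:\Lip(f)\le1,\ f=0\text{ on }M\setminus Q\}.
\end{equation*}
If $f_Q$ attains this maximum, then $\sum_Qf_Q$ is $2K$-Lipschitz, because at most $2K$ cells contain one of two given points. Therefore
\begin{equation}\label{eq:sum}
 \sum_{Q\in\cQ}\|x\|_Q\le2K\|x\|.
\end{equation}
Choose a point $c_Q\in Q$ in every cell. For $f:M\to\R$, put
\begin{equation*}
 \sigma_Q(f)^2=\sum_{Q'}\left(\frac{f(c_Q)-f(c_{Q'})}{d(c_Q,c_{Q'})}\right)^2,
\end{equation*}
where the sum is over the cells $Q'$ with $c_Q\in Q'$ and $c_{Q'}\ne c_Q$. Then $\sigma_Q$ is a Hilbertian seminorm, and
\begin{equation}\label{eq:sigma}
 \sigma_Q(f)^2\le K\Lip(f)^2.
\end{equation}

\begin{proposition}\label{prop:trunc}
Let $0<\varepsilon\le1$, let $\Lip(f)\le2$, and put $\cB=\{Q\in\cQ:\sigma_Q(f)>\varepsilon/(2\beta)\}$. Then, for all $x,y\in\tc(M)$,
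\begin{equation}\label{eq:trunc}
 \langle x,f\rangle\le\varepsilon\|x\|+3\beta\|x-y\|+6\beta\sum_{Q\in\cB}\min\{\|x\|_Q,\|y\|_Q\}.
\end{equation}
\end{proposition}

\begin{proof}
Enumerate $\cB=\{Q_1,\dots,Q_l\}$ so that, for some $0\le k\le l$, we have $\|y\|_{Q_i}\le\|x\|_{Q_i}$ exactly when $i\le k$. Put
\begin{equation*}
 r_0=0,\qquad r_i(a)=\max_{j\le i}\dist(a,M\setminus Q_j)\quad(1\le i\le l),
\end{equation*}
with $\dist(a,\emptyset)=\infty$. Each $r_i$ is either $1$-Lipschitz or identically infinite.

\step{Step 1: remove a function with small Lipschitz constant.}
We claim that $f=g+h$, where
\begin{equation}\label{eq:gh}
 \Lip(g)\le\varepsilon,\qquad\Lip(h)\le3,\qquad|h|\le3\beta r_l.
\end{equation}
If $r_l$ is infinite, take $g=0$. Otherwise, let $Z=\{c_Q:Q\notin\cB\}$. Given $a\in M$, choose a cell $Q\supset B(a,r_l(a))$ with $\diam Q\le\beta r_l(a)$. Then $\dist(a,M\setminus Q)>r_l(a)$, so $Q\notin\cB$. Hence $Z$ is nonempty and
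\begin{equation*}
 \dist(a,Z)\le\beta r_l(a).
\end{equation*}
Next, let $z,z'\in Z$ be distinct. There is a cell $Q'$ containing both points with $\diam Q'\le\beta d(z,z')$. Since $z=c_Q$ for some $Q\notin\cB$,
\begin{equation*}
 |f(z)-f(c_{Q'})|\le\frac{\varepsilon}{2\beta}\,d(z,c_{Q'})\le\frac\varepsilon2\,d(z,z').
\end{equation*}
The same holds for $z'$, so $f|_Z$ is $\varepsilon$-Lipschitz. Let $g$ be an $\varepsilon$-Lipschitz extension of $f|_Z$ to $M$. The function $h=f-g$ is $3$-Lipschitz and vanishes on $Z$, which gives \eqref{eq:gh}.

\step{Step 2: distribute the remainder among the cells.}
For $0\le i\le l$, define
\begin{equation*}
 h_i=\max\{-3\beta r_i,\min\{h,3\beta r_i\}\}.
\end{equation*}
Each $h_i$ is $3\beta$-Lipschitz, $h_0=0$, and $h_l=h$ by \eqref{eq:gh}. Outside $Q_i$ we have $r_i=r_{i-1}$. Thus $h_i-h_{i-1}$ is $6\beta$-Lipschitz and vanishes outside $Q_i$. Consequently,
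\begin{align*}
 \langle x,h\rangle
 &=\langle x-y,h_k\rangle+\sum_{i\le k}\langle y,h_i-h_{i-1}\rangle+\sum_{i>k}\langle x,h_i-h_{i-1}\rangle\\
 &\le3\beta\|x-y\|+6\beta\sum_{i\le k}\|y\|_{Q_i}+6\beta\sum_{i>k}\|x\|_{Q_i}.
\end{align*}
Adding $\langle x,g\rangle\le\varepsilon\|x\|$ proves \eqref{eq:trunc}.
\end{proof}

\section{Proof of the main result}\label{sec:main}

We first treat chains whose nontrivial eigenvalues are very small, and then pass to a power of a given chain. The use of a power to compensate for a polynomial loss is borrowed from Naor \cite{Naor17}.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Put $\theta=(432\beta^2K^{3/2})^{-1}$. Let $P=(p_{uv})$ be a stochastic matrix, reversible with respect to $\pi$, whose norm on the mean zero functions in $L_2(\pi)$ is at most $\theta$. Write $\E$ for the expectation over a pair $(u,v)$ with distribution $\pi_up_{uv}$. This distribution is symmetric and has marginals $\pi$. After a translation, we may assume that $\E x_v=0$. Set
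\begin{equation*}
 S=\E\|x_v\|,\qquad D=\E\|x_u-x_v\|.
\end{equation*}
The first two steps show that $S\le8\beta D$.

\step{Step 1: find test functions that are rarely large on any given cell.}
Choose $1$-Lipschitz functions $\varphi_v$ with $\langle x_v,\varphi_v\rangle=\|x_v\|$, and put
\begin{equation*}
 f_v=\sum_up_{vu}\varphi_u-\sum_u\pi_u\varphi_u.
\end{equation*}
Then $\Lip(f_v)\le2$ and
\begin{equation}\label{eq:test}
 \E\langle x_v,f_v\rangle=\E\langle x_v,\varphi_u\rangle\ge\E\bigl(\|x_u\|-\|x_u-x_v\|\bigr)=S-D.
\end{equation}
Since $\sigma_Q$ is Hilbertian, the assumption on $P$ and \eqref{eq:sigma} give
\begin{equation*}
 \E\,\sigma_Q(f_v)^2\le\theta^2\,\E\,\sigma_Q(\varphi_v)^2\le K\theta^2.
\end{equation*}
Hence the set $V_Q=\{v:\sigma_Q(f_v)>1/(8\beta)\}$ satisfies $\pi(V_Q)\le64\beta^2K\theta^2$.

\step{Step 2: estimate the error term.}
Fix $Q$ and put $s(v)=\|x_v\|_Q^{1/2}$. A minimum is at most the geometric mean, so
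\begin{align*}
 \E\bigl[\mathbf 1_{V_Q}(v)\min\{\|x_u\|_Q,\|x_v\|_Q\}\bigr]
 &\le\langle\mathbf 1_{V_Q}s,Ps\rangle_{L_2(\pi)}\\
 &\le\|\mathbf 1_{V_Q}s\|_{L_1(\pi)}\|s\|_{L_1(\pi)}+\theta\|s\|_{L_2(\pi)}^2\\
 &\le\bigl(\pi(V_Q)^{1/2}+\theta\bigr)\|s\|_{L_2(\pi)}^2
 \le9\beta\sqrt K\,\theta\,\E\|x_v\|_Q.
\end{align*}
Apply Proposition~\ref{prop:trunc} with $\varepsilon=1/4$, $f=f_v$, $x=x_v$ and $y=x_u$, and take expectations. By \eqref{eq:test} and \eqref{eq:sum},
\begin{equation*}
 S-D\le\frac S4+3\beta D+108\beta^2K^{3/2}\theta S=\frac S2+3\beta D.
\end{equation*}
Thus $S\le8\beta D$, and therefore
\begin{equation}\label{eq:strong}
 \sum_{u,v}\pi_u\pi_v\|x_u-x_v\|\le2S\le16\beta\sum_{u,v}\pi_up_{uv}\|x_u-x_v\|.
\end{equation}

\step{Step 3: pass to an arbitrary chain.}
Let $A$ be as in \eqref{eq:gap}. We may assume that $\delta=1-\lambda_2(A)$ is positive, and we have $\delta\le2$. On mean zero functions, the eigenvalues of $(I+A)/2$ lie in $[0,1-\delta/2]$. So \eqref{eq:strong} applies to
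\begin{equation*}
 P=\Bigl(\frac{I+A}2\Bigr)^t,\qquad t=\lceil2\delta^{-1}\log(1/\theta)\rceil.
\end{equation*}
By stationarity and the triangle inequality,
\begin{equation*}
 \sum_{u,v}\pi_up_{uv}\|x_u-x_v\|\le\frac t2\sum_{u,v}\pi_ua_{uv}\|x_u-x_v\|.
\end{equation*}
Finally, $\delta t/2\le1+\log(1/\theta)\le2\log(35\beta K)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Normalize the least nonzero distance to be $1$. Suppose first that $M$ is $\lambda$-doubling. For $0\le k\le\lceil\log_2\Delta\rceil$, take a maximal set $Z_k$ whose distinct points are at distance greater than $2^k$. Let $\cQ$ consist of the singletons and the balls $B(z,2^{k+1})$, $z\in Z_k$. Every ball of radius $2^k$ lies in one of the latter. A ball of radius $2^{k+1}$ is covered by $\lambda^2$ balls of radius $2^{k-1}$, so it contains at most $\lambda^2$ points of $Z_k$. It follows that $\cQ$ is a $(\beta,K)$-cover with
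\begin{equation}\label{eq:doubling}
 \beta=8,\qquad K=1+\lambda^2(2+\log_2\Delta),
\end{equation}
and Theorem~\ref{thm:cover} applies.

For graphs, we use the sparse cover theorem of \cite{AGMW}: there are $\beta_h$ and $k_h$ such that, for every weighted graph with no $K_h$ minor and every $r>0$, some family of sets of diameter at most $\beta_hr$ and multiplicity at most $k_h$ has the property that each ball of radius $r$ lies in one of its members. Taking these families for $r=2^k$, together with the singletons, gives a $(2\beta_h,1+k_h(2+\log_2\Delta))$-cover.
\end{proof}

For completeness, we recall why \eqref{eq:gap} implies \eqref{eq:embedding}; the converse follows from the variational formula for $\lambda_2$. Let $\mu=\sum\pi_v\delta_{x_v}$, with distinct $x_v$ and positive $\pi_v$. Maximize $\sum\pi_u\pi_v|\phi_u-\phi_v|^2$ over Euclidean configurations with $|\phi_u-\phi_v|^2\le\|x_u-x_v\|$. This semidefinite program is strictly feasible. Its value is therefore the infimum of $\sum\omega_{uv}\|x_u-x_v\|$ over the symmetric nonnegative matrices $\omega$ such that
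\begin{equation*}
 \sum_{u,v}\omega_{uv}(s_u-s_v)^2\ge\sum_{u,v}\pi_u\pi_v(s_u-s_v)^2\quad\text{for all real vectors }s.
\end{equation*}
For such an $\omega$ and small $\varepsilon>0$, the off-diagonal entries $a_{uv}=\varepsilon\omega_{uv}/\pi_u$ define a reversible chain with $1-\lambda_2(A)\ge\varepsilon$. By \eqref{eq:gap}, the value is at least $\gamma^{-1}\sum\pi_u\pi_v\|x_u-x_v\|$. The optimal map extends to $X$ by Minty's theorem \cite{Min}, which says that $\frac12$-H\"older maps from a subset of a metric space into a Hilbert space extend with the same constant.

\section{Near neighbor search}

The map just obtained is not explicit. To prove Theorem~\ref{thm:ann}, we replace the power of the chain by Moreau's quadratic regularization \cite{Mor} of the dual problem. As in \cite{DKOS}, the quadratic form is weighted by an average of the given vectors. The surrounding scheme, a tree that alternates dense balls with random partitions, follows \cite{ANNRW1,KNT}.

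Fix $0<\rho\le1$, and write $\E_i$ for the average over $1\le i\le N$. Let $x_1,\dots,x_N$ be points of a metric space. A \emph{separator with balance $\tau$} is a random partition of $\{1,\dots,N\}$ into parts of size at most $(1-\tau)N$, together with a random rule that sends each point of the space to at most one part. We require that, if $P(i)$ is the part containing $i$, then
\begin{equation}\label{eq:sep}
 \E\Bigl[\mathbf 1_{\{y\text{ is sent to }P(i)\}}\Bigl(\frac N{|P(i)|}\Bigr)^\rho\Bigr]\ge1
 \qquad\text{whenever }\dist(y,x_i)\le1.
\end{equation}
We begin with Euclidean space, where we combine Gaussian hashing \cite{DIIM} with a ball-growing argument.

\begin{proposition}\label{prop:euclid}
There is an absolute constant $C_1$ with the following property. Let $J\ge1$ and $R\ge C_1J/\rho^2$. If points $\xi_1,\dots,\xi_N$ of a Euclidean space satisfy
\begin{equation*}
 \E_i\xi_i=0,\qquad\E_i|\xi_i|^2\ge\frac R{64J},\qquad\max_{i,j}|\xi_i-\xi_j|^2\le2R,
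\end{equation*}
then they have a separator with balance $1/(512J)$.
\end{proposition}

\begin{proof}
Put $T=800/\rho$. Suppose first that, for every $i$, more than half of the $j$ satisfy $|\xi_i-\xi_j|>T$. Partition the space according to the value of $\lfloor\langle g,\xi\rangle/T+U\rfloor$, where $g$ is a standard Gaussian vector and $U$ is independent and uniform on $[0,1]$. Points at distance at most $1$ are separated with probability at most $1/T$. Points at distance greater than $T$ are separated with probability at least $0.3$. So the expected fraction of separated pairs $(i,j)$ is at least $0.15$. If some part has more than $39N/40$ indices, this fraction is less than $0.05$. Hence, with probability at least $0.1$, all parts have size at most $39N/40$. Condition on this event. The left side of \eqref{eq:sep} is then at least $(1-10/T)(1+\rho/40)\ge1$.

Otherwise, there is an $i_0$ such that $F(\xi)=|\xi-\xi_{i_0}|$ is at most $T$ on at least half of the points. Put $k(\tau)=\lceil5\rho^{-1}\log(1/\tau)\rceil$, and let $l_0$ be the least integer with $2^{-l_0}\le1/(256J)$. We claim that, for some $\tau=2^{-l}$ with $3\le l\le l_0$, at least $\tau N$ points satisfy $F>T+k(\tau)$. If not, then
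\begin{equation*}
 \frac R{64J}\le\E_iF(\xi_i)^2\le\bigl(T+k(1/8)\bigr)^2+\sum_{l\ge3}2^{-l}\bigl(T+k(2^{-l-1})\bigr)^2+2^{-l_0}\cdot2R\le\frac C{\rho^2}+\frac R{128J},
\end{equation*}
which is impossible for large $C_1$.

Fix such a $\tau$ and put $\Sigma_j=\min\{1,2\tau((1+\rho/4)^j-1)\}$. Then $\Sigma_0=0$, $\Sigma_{k(\tau)}=1$, and
\begin{equation*}
 \Sigma_j-\Sigma_{j-1}\le\frac{\rho\tau}2+\frac\rho4\Sigma_{j-1}.
\end{equation*}
Choose $j\in\{1,\dots,k(\tau)\}$ with probability $\Sigma_j-\Sigma_{j-1}$, and split the space into $\{F\le T+j\}$ and $\{F>T+j\}$. These parts contain at most $(1-\tau)N$ and $N/2$ points, respectively. Two points at distance at most $1$ are separated by at most one value of $j$. If there is none, \eqref{eq:sep} is clear. If $j$ is that value, both points lie in the outer part for smaller values and in the inner part for larger ones. Since $\tau\le1/8$, the left side of \eqref{eq:sep} is at least
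\begin{equation*}
 \Sigma_{j-1}\Bigl(1+\frac\rho2\Bigr)+(1-\Sigma_j)(1+\rho\tau)
 \ge1+\rho\tau+\frac{3\rho}8\Sigma_{j-1}-\frac98(\Sigma_j-\Sigma_{j-1})\ge1.\qedhere
\end{equation*}
\end{proof}

Now let $M$ have a $(\beta,K)$-cover, and set
\begin{equation*}
 H=\bigl(2^{20}\beta K/\rho\bigr)^{1/\rho},\qquad
 J=\bigl\lceil\log_2(2^{33}\beta^3K^2H)\bigr\rceil,\qquad
 R_0=\max\{768\beta,\,C_1J/\rho^2\}.
\end{equation*}
Note that $J\le C\rho^{-1}\log(2\beta K/\rho)$.

\begin{proposition}\label{prop:sep}
Let $R\ge R_0$. If $x_1,\dots,x_N$ lie in the ball $B(0,R)$ of $\tc(M)$ and $\E_i\E_j\|x_i-x_j\|\ge R/8$, then they have a separator in $B(0,R)$ with balance $1/(512J)$.
\end{proposition}

\begin{proof}
Put $w_Q=\E_i\|x_i\|_Q$, and define a Hilbertian seminorm by
\begin{equation*}
 |f|^2=\frac1{2KR}\sum_{Q\in\cQ}w_Q\,\sigma_Q(f)^2.
\end{equation*}
Let $\mathcal L$ be the set of $1$-Lipschitz functions vanishing at a fixed base point. By \eqref{eq:sum} and \eqref{eq:sigma}, $|f|^2\le K$ on $\mathcal L$.

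\step{Step 1: regularize the dual problem.}
For $s>0$, let
\begin{equation}\label{eq:ms}
 m(s)=\max\Bigl\{\E_i\bigl[\langle x_i,f_i\rangle-s|f_i|^2\bigr]:f_1,\dots,f_N\in\mathcal L,\ \E_if_i=0\Bigr\},
\end{equation}
and let $(f_i^s)_i$ be a maximizer. Choose $\varphi_{ij}=-\varphi_{ji}\in\mathcal L$ norming $x_i-x_j$. The functions $f_i=\E_j\varphi_{ij}$ are admissible and satisfy $\E_i\langle x_i,f_i\rangle\ge R/16$. Hence, with $s_k=2^kR/(64K)$, we have $m(s_0)\ge3R/64$. Since $(f_i^s)_i$ is admissible for every value of the parameter,
\begin{equation*}
 m(2s)\ge m(s)-s\,\E_i|f_i^s|^2.
\end{equation*}
It follows that one of the following alternatives holds.
\begin{enumerate}
\item[(A)] For some $s\in\{s_0,\dots,s_{J-1}\}$, we have $s\,\E_i|f_i^s|^2\ge R/(64J)$.
\item[(B)] $m(s_J)\ge R/32$. In this case the functions $f_i=f_i^{s_J}$ satisfy
\begin{equation}\label{eq:B}
 \E_i\langle x_i,f_i\rangle\ge R/32,\qquad\E_i|f_i|^2\le R/s_J=64K2^{-J}.
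\end{equation}
\end{enumerate}

\step{Step 2: a Euclidean map in case \textup{(A)}.}
The constraints in \eqref{eq:ms} are linear, so there is a Lagrange multiplier $z\in\tc(M)$ for the constraint $\E_if_i=0$. That is, each $f_i^s$ maximizes $\langle x_i-z,f\rangle-s|f|^2$ over $\mathcal L$. For arbitrary $y,y'\in\tc(M)$, let $f_y$ and $f_{y'}$ be maximizers of the same expression with $x_i$ replaced by $y$ and $y'$. Adding the two first order optimality conditions gives
\begin{equation*}
 2s|f_y-f_{y'}|^2\le\langle y-y',f_y-f_{y'}\rangle\le2\|y-y'\|.
\end{equation*}
Thus $\phi(y)=\sqrt s\,f_y$ is a well defined element of the Euclidean space associated with $|\cdot|$, and $|\phi(y)-\phi(y')|^2\le\|y-y'\|$. The points $\xi_i=\phi(x_i)=\sqrt s\,f_i^s$ satisfy the hypotheses of Proposition~\ref{prop:euclid}. Composing its separator with $\phi$ gives the required one.

\step{Step 3: hashing by rare cells in case \textup{(B)}.}
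Put $\cB_i=\{Q:\sigma_Q(f_i)>1/(256\beta)\}$. Call a cell \emph{rare} if it belongs to $\cB_i$ for at most $N/H$ indices $i$, and \emph{common} otherwise. A common cell has $\E_i\sigma_Q(f_i)^2\ge2^{-16}\beta^{-2}H^{-1}$. By \eqref{eq:B} and the choice of $J$,
\begin{equation*}
 6\beta\sum_{Q\text{ common}}w_Q\le6\beta\cdot2^{16}\beta^2H\cdot128K^2R\,2^{-J}\le\frac R{128}.
\end{equation*}
The numbers
\begin{equation*}
 a_i=\langle x_i,f_i\rangle-6\beta\sum_{Q\text{ common}}\|x_i\|_Q
\end{equation*}
are therefore at most $R$ and have mean at least $3R/128$. So $I=\{i:a_i\ge R/64\}$ has at least $N/128$ elements.

For $i\in I$, let $u^i_Q=\|x_i\|_Q$ if $Q\in\cB_i$ is rare, and $u^i_Q=0$ otherwise. For $y\in B(0,R)$, let $u^y_Q=\|y\|_Q$. If $i\in I$ and $\|y-x_i\|\le1$, then Proposition~\ref{prop:trunc} with $\varepsilon=1/128$ gives
\begin{equation}\label{eq:overlap}
 6\beta\sum_Q\min\{u^i_Q,u^y_Q\}\ge a_i-\frac R{128}-3\beta\ge\frac R{256}.
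\end{equation}
We now use correlated sampling, as in \cite{Cha}. Let $(e_Q)$ be independent standard exponential variables. For a nonzero vector $u\ge0$, let $h(u)$ be the cell minimizing $e_Q/u_Q$. If $u_Q,u'_Q>0$, then
\begin{equation*}
 \mathbb P\{h(u)=h(u')=Q\}=\Bigl(\sum_{Q'}\max\Bigl\{\frac{u_{Q'}}{u_Q},\frac{u'_{Q'}}{u'_Q}\Bigr\}\Bigr)^{-1}\ge\frac{\min\{u_Q,u'_Q\}}{\|u\|_1+\|u'\|_1}.
\end{equation*}
By \eqref{eq:sum}, $\|u^i\|_1+\|u^y\|_1\le4KR$. So \eqref{eq:overlap} shows that $h(u^i)=h(u^y)$ with probability at least $2^{-13}/(\beta K)$.

Partition $I$ according to the value of $h(u^i)$, and let the complement of $I$ be one more part. Each part of $I$ has at most $N/H$ elements, because $h(u^i)$ is a rare member of $\cB_i$. Toss an independent coin. With probability $1-\rho/128$, send $y$ to the complement of $I$. Otherwise, send it to the part labeled $h(u^y)$, if there is one. The left side of \eqref{eq:sep} is at least
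\begin{equation*}
 \Bigl(1-\frac\rho{128}\Bigr)\Bigl(1-\frac1{128}\Bigr)^{-\rho}\ge1\quad(i\notin I),\qquad
 \frac\rho{128}\cdot\frac{2^{-13}}{\beta K}\,H^\rho=1\quad(i\in I).\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ann}]
Use the cover \eqref{eq:doubling}, with $\lambda\le|M|$ the least doubling constant. Then $R_0+1\le C_\rho\log(\lambda\log(4\Delta))$ and $|\cQ|\le K|M|\le b^{O(1)}$.

We build a random tree. At a node holding data points $p_1,\dots,p_N$, let $R$ be the least radius for which a ball $B(p_0,R)$ centered at a data point contains more than half of them.

If $R\le R_0$, the node has at most one child, which holds the points outside this ball. A query $q$ with $\|q-p_0\|\le R_0+1$ is answered by $p_0$. Any other query is at distance greater than $1$ from the ball, and is passed to the child.

If $R>R_0$, consider the map
\begin{equation*}
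 \iota(p)=\tfrac12(p-p_0)\min\{1,2R/\|p-p_0\|\},\qquad\iota(p_0)=0.
\end{equation*}
It takes values in $B(0,R)$. It is $1$-Lipschitz, because the radial retraction onto a ball is $2$-Lipschitz. By the minimality of $R$, every data point $p_i$ is at distance at least $R$ from at least half of the points $p_j$. If, moreover, $p_i\in B(p_0,R)$, then $\|\iota(p_i)-\iota(p_j)\|\ge R/2$ for these $j$. Hence Proposition~\ref{prop:sep} applies to $x_i=\iota(p_i)$. The children of the node hold the parts of the resulting separator, and a query $q$ is passed to the part to which $\iota(q)$ is sent. The subtrees are constructed independently.

Every answer is within distance $R_0+1$ of the query. By \eqref{eq:sep} and induction on $N$, a query within distance $1$ of a data point receives an answer with probability at least $N^{-\rho}$. With $\lceil2N^\rho\rceil$ independent trees, the probability of an answer is at least $1-e^{-2}>3/4$.

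Each tree has at most $2N$ nodes and depth $O(J\log(2N))$. Apart from the list of its children, a node stores $b^{O(1)}$ numbers: $p_0$, $R$, the weights $w_Q$, the parameters $s$ and $z$, and the data defining the partition. At each node, a query solves at most $|\cQ|+1$ linear programs and one convex quadratic program in $|M|$ variables, and then looks up a child. The construction requires only these programs for the data points, the norms of their differences, and the programs \eqref{eq:ms} with their multipliers. The conditioning in Proposition~\ref{prop:euclid} takes at most ten trials on average.
\end{proof}

Steps 1 and 2 of Proposition~\ref{prop:sep} apply to any normed space $X$ of dimension $k$. Take for $\mathcal L$ the dual unit ball, put $K=k$, and use John's theorem to choose a Euclidean norm with $\|f\|_{X^*}\le|f|\le\sqrt k\,\|f\|_{X^*}$. The multiplier $z$ exists because $0$ is interior to $\mathcal L$, and \eqref{eq:B} is impossible once $2^J>2^{16}k$. The same tree therefore has approximation $O(\rho^{-2}\log(2k))$, and a query needs only to evaluate norms and maximize concave quadratic functions over the dual ball. This approximation was obtained in the cell-probe model in \cite{ANNRW1}; see \cite{ANNRW2} for a weaker bound with efficient queries.

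\section{The lower bounds}

We first recall the example of Khot and Naor \cite{KN}. For large $d$, let $W\subset\mathbb F_2^d$ be a linear code of dimension at least $d/4$ and minimum weight at least $cd$. The simple random walk on $\mathbb F_2^d/W^\perp$ has eigenvalues $1-2|\xi|/d$, $\xi\in W$, so its spectral gap is at least $2c$. The quotient has at least $2^{d/4}$ points, so its average distance is at least a constant multiple of $d$. The transportation cost between the uniform measures on two cosets equals the distance between the cosets. Hence $\gamma(\tc(\{0,1\}^d))$ is at least a constant multiple of $d$, while the cube is $2^d$-doubling.

The spaces in Theorem~\ref{thm:lower} are families of parallel geodesics that approach each other at many scales, in the spirit of Laakso \cite{Laa}. Moving mass along the geodesics is expensive at each scale separately, but the movements at different scales are orthogonal and largely cancel.

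\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $G$ be a connected graph on $[m]$, $m\ge2$, with graph metric $d_G$. We construct a $64$-doubling space $M$ with $\log\Delta\le m^C$, and points $x_v\in\tc(M)$ such that
\begin{equation}\label{eq:embed-G}
 \tfrac14d_G(u,v)\le\|x_u-x_v\|\le2d_G(u,v).
\end{equation}
If $G$ is a $3$-regular expander, its average distance is at least $c\log m$. So \eqref{eq:gap} and \eqref{eq:embed-G} give $\gamma(\tc(M))\ge c'\log m\ge c''\log\log\Delta$, as required.

\step{Step 1: construct the space.}
Put $T=4m^4$. There are $T$-periodic, $1$-Lipschitz curves $\zeta_v:\R\to[0,m^2]^2\subset\ell_\infty^2$, $v\in[m]$, such that
\begin{equation*}
 \|\zeta_u(t)-\zeta_v(t)\|_\infty\ge d_G(u,v)\quad\text{for all }u,v,t,
\end{equation*}
with equality at some integer time $t_{uv}\in[0,T)$ whenever $uv$ is an edge. Indeed, let $\zeta_v$ rest at $(mv,0)$. For each edge $uv$ in turn, let $\zeta_u$ rise at unit speed to height $m$, move horizontally to $(mv,m)$, descend to $(mv,1)$, and return by the same route. Each excursion takes time at most $4m^2$.

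Put $n=2mT^2$ and $L=T^n$. Let $M$ consist of the pairs $(t,a)$, where $t\in\{0,\dots,L\}$ and $a=(a_0,\dots,a_{n-1})\in[m]^n$. Give it the supremum metric induced by
\begin{equation*}
 (t,a)\longmapsto\Bigl(t,\bigl(T^j\zeta_{a_j}(t/T^j)\bigr)_{0\le j<n}\Bigr).
\end{equation*}
For fixed $a$, every coordinate is a $1$-Lipschitz function of $t$. Hence $d((t,a),(t',a))=|t-t'|$, and
\begin{equation}\label{eq:separated}
 d((t,a),(t',a'))\ge\max\bigl\{|t-t'|,\ T^jd_G(a_j,a'_j)-|t-t'|\bigr\}\ge\tfrac12T^jd_G(a_j,a'_j).
\end{equation}
The diameter is $L$, so $L\le\Delta\le2L$ and $\log\Delta\le m^C$.

Consider a ball of radius $r$. If $T^j>2r$, then $a_j$ is constant on the ball by \eqref{eq:separated}, so the $j$th coordinate is a $1$-Lipschitz function of $t$ there. If $m^2T^j\le r/4$, the $j$th coordinate varies by at most $r/4$. Since $T\ge8m^2$, at most one other index $j$ remains. Divide the range of $t$ into $4$ intervals of length $r/2$, and the range of the remaining coordinate into $16$ squares of side $r/2$. This divides the ball into at most $64$ sets of diameter at most $r/2$. Thus $M$ is $64$-doubling.

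\step{Step 2: define the points and prove the lower estimate.}
Let $\mu_t$ be the uniform probability measure on $\{t\}\times[m]^n$, and let $\mu_{j,t,v}$ be the uniform probability measure on its subset $\{a_j=v\}$. Let $\Theta_j$ be the set of multiples of $T^{j+1}$ in $[0,L)$, so that $|\Theta_j|=L/T^{j+1}$. Define
\begin{equation*}
 x_v=\frac T{nL}\sum_{j=0}^{n-1}\sum_{t\in\Theta_j}(\mu_{j,t,v}-\mu_t).
\end{equation*}
Fix $u,v$ and put $f(t,a)=\sum_jT^jd_G(a_j,v)$. If $j$ is the largest index with $a_j\ne a'_j$, then
\begin{equation*}
 |f(t,a)-f(t',a')|\le T^jd_G(a_j,a'_j)+m\sum_{i<j}T^i\le2T^jd_G(a_j,a'_j).
\end{equation*}
By \eqref{eq:separated}, $f$ is $4$-Lipschitz. Also $\langle\mu_{j,t,u}-\mu_{j,t,v},f\rangle=T^jd_G(u,v)$, whence $\langle x_u-x_v,f\rangle=d_G(u,v)$. This gives the first inequality in \eqref{eq:embed-G}.

\step{Step 3: prove the upper estimate.}
It suffices to consider an edge $uv$. Let $f$ be any $1$-Lipschitz function on $M$, and let $\E_a$ denote the average over $[m]^n$. The functions
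\begin{equation*}
 \xi_j(a)=m\bigl(\mathbf 1_{\{a_j=u\}}-\mathbf 1_{\{a_j=v\}}\bigr)
\end{equation*}
are orthogonal, and $\E_a\xi_j^2=2m$. For $t\in\Theta_j$, put $t^*=t+T^jt_{uv}$. At time $t^*$, changing $a_j$ from $u$ to $v$ moves a point by exactly $T^j$. Therefore
\begin{equation*}
 \langle\mu_{j,t,u}-\mu_{j,t,v},f\rangle=\E_a\bigl[\xi_j(a)f(t,a)\bigr]
 \le T^j+\sum_{t\le k<t^*}\E_a\bigl[\xi_j(a)\bigl(f(k,a)-f(k+1,a)\bigr)\bigr].
\end{equation*}
For fixed $j$, the intervals $[t,t^*)$, $t\in\Theta_j$, are disjoint. Let $S_k$ be the set of $j$ for which one of them contains $k$. Summing over $j$ and $t$, and using $|f(k,a)-f(k+1,a)|\le1$, we obtain
\begin{equation*}
 \langle x_u-x_v,f\rangle\le1+\frac T{nL}\sum_{k=0}^{L-1}\E_a\Bigl|\sum_{j\in S_k}\xi_j\Bigr|\le1+\frac Tn\sqrt{2mn}=2.
\end{equation*}
This proves \eqref{eq:embed-G} and the theorem.
\end{proof}

\end{document}
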